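\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{definition}
\newtheorem{Definition}{Definition}[section]
\newtheorem{Remark}[Definition]{Remark}
\newtheorem*{Questionx}{Question}
\theoremstyle{plain}
\newtheorem{Theorem}[Definition]{Theorem}
\newtheorem*{Theoremx}{Theorem}
\newtheorem{Proposition}[Definition]{Proposition}
\newtheorem{Lemma}[Definition]{Lemma}

\newcommand{\OO}{\mathcal O}
\newcommand{\FF}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Fbar}{\overline{\FF}_p}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\Griff}{\operatorname{Griff}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\dlog}{\operatorname{dlog}}
\newcommand{\length}{\operatorname{length}}

\title[Cycles of order $p$ on Fermat threefolds]{Most Non-Ordinary Fermat Threefolds Have Infinitely Many Cycle Classes of Order $p$}
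\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $Y$ be the Fermat threefold of degree $m\geq5$, $m\neq8$, over $\Fbar$, where $p\nmid m$ and either $p>2m$ or $p\equiv1\bmod4$. We show that the $p$-torsion subgroups of $\CH^2(Y)$ and of the Griffiths group are finite if and only if $p\equiv1\bmod m$. The proof rests on a criterion, in terms of Witt vector cohomology, for the curves in a pencil of ordinary surfaces to span an infinite group modulo $p$. The criterion also applies to Kuga--Sato threefolds at all odd non-ordinary primes of good reduction.
\end{abstract}

\maketitle

\section{Introduction}

The group $\CH^2(X)[\ell]$ of a smooth projective variety over an algebraically closed field is finite for every prime $\ell$ different from the characteristic. This is a theorem of Merkurjev and Suslin \cite{MS}. Over the complex numbers, most other finiteness statements fail. Clemens \cite{Cl} showed that the Griffiths group of a very general quintic threefold has infinite rank. Schoen \cite{Sch3} and Totaro \cite{To} found Chow groups that are infinite modulo $\ell$, and Schreieder \cite{Schr} found infinite $2$-torsion in codimension three.

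Over $\Fbar$, one expects homologically trivial cycles to be torsion, and Soul\'e \cite{So} proved this for Fermat threefolds. The $\ell$-primary part of Griffiths groups over $\Fbar$ was studied for $\ell\neq p$ by Schoen \cite{Sch2}, and recently by Scavia and Suzuki \cite{SS}. Gordon and Joshi \cite{GJ} showed that the Griffiths group of a supersingular Fermat threefold is $p$-primary. These methods do not see the $p$-primary part, which leaves the following problem.

\begin{Questionx}
Can the Griffiths group of a Fermat threefold $Y$ over $\Fbar$ have $p$-torsion? When is $\CH^2(Y)[p]$ finite?
\end{Questionx}

For every degree $m\geq5$ other than $8$, we give the answer in all but finitely many characteristics.

\begin{Theoremx}
Let $Y\subset\PP^4$ be the Fermat threefold of degree $m\geq5$, $m\neq8$, over $\Fbar$. Assume that $p\nmid m$, and that $p>2m$ or $p\equiv1\bmod4$. Then the groups
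$$\CH^2(Y)[p],\qquad \Griff^2(Y)[p],\qquad \CH^2(Y)/p$$
are all finite if $p\equiv1\bmod m$, and all infinite otherwise.
\end{Theoremx}

Thus, the dividing line is ordinarity, and $Y$ need not be supersingular for these groups to be infinite. For instance, the theorem applies to the Fermat quintic for all $p\geq11$.

To see why one may hope for such a result, recall Artin's discovery \cite{Ar} that the flat cohomology of a supersingular K3 surface contains continuous families of classes. By Illusie and Raynaud \cite{IR}, such families occur in logarithmic Hodge--Witt cohomology whenever Hodge--Witt cohomology is not finitely generated. For divisors, only finitely many members of a family are algebraic, because N\'eron--Severi groups are finitely generated. Our second theorem shows that curves on threefolds behave differently.

\begin{Theoremx}
Let $f:X\to B$ be a fibration of a smooth projective threefold over a curve in characteristic $p$, whose geometric generic fiber is an ordinary K3 surface (resp.\ an ordinary Abelian surface). Assume that
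\begin{enumerate}
\item $R^2f_*\OO_X$ is invertible, and all zeros of the Hasse invariant have order less than $p$, and
\item infinitely many smooth fibers have Picard rank $20$ (resp.\ $4$).
\end{enumerate}
If $H^3(X,W\OO_X)$ is not finitely generated, then the curves contained in fibers of $f$ span an infinite subgroup of $\CH^2(X)/p$.
\end{Theoremx}

The cycles are the complex multiplication cycles of Schoen \cite{Sch1} and their analogs for K3 surfaces. We detect them by integrating classes in $H^1(X,\Omega^1_X/B_n)$, where $B_n$ is the sheaf of iterated boundaries of the Cartier operator. The dimension of this space is unbounded in $n$. The main point is that the classes with vanishing integrals over all vertical curves die in $H^3(X,W_n\OO_X)$.

A quotient of the Fermat threefold carries such a fibration, which gives the first theorem. Fiber products of elliptic surfaces provide further examples.

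\begin{Theoremx}
Let $N\geq5$ and $p\nmid 2N$, and let $X$ be the Kuga--Sato threefold over $X_1(N)_{\Fbar}$. If some eigenvalue of $T_p$ on $S_4(\Gamma_1(N))$ is not a $p$-adic unit, then $\CH^2(X)/p$ is infinite.
\end{Theoremx}

The cases that our method does not reach are listed in Section \ref{subsec:small}.
\medskip

Here is the plan of the article.

In Section \ref{sec:pairing}, we construct the pairing with one-cycles and collect some facts on Witt vector cohomology.

In Section \ref{sec:pencils}, we study this pairing on a pencil of ordinary surfaces and prove the criterion.

In Section \ref{sec:fermat}, we treat Fermat threefolds.

In Section \ref{sec:products}, we treat fiber products of elliptic surfaces.

\section{A pairing with one-cycles}\label{sec:pairing}

This section sets up our invariants of one-cycles. Throughout, $k$ is an algebraically closed field of characteristic $p$, and $W=W(k)$.

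\subsection{Iterated boundaries}
For a smooth variety $X$ over $k$, let $B_n=B_{n,X}\subset\Omega^1_X$ be the image of Serre's map
$$W_n\OO_X\to\Omega^1_X,\qquad (a_0,\dots,a_{n-1})\mapsto\sum_i a_i^{p^{n-1-i}-1}\,da_i .$$
By \cite[Section 7]{Se} and \cite[I.3.11]{Il}, there is an exact sequence
\begin{equation}\label{eq:serre}
0\to W_n\OO_X\xrightarrow{F}W_n\OO_X\to B_n\to0 .
\end{equation}
Van der Geer and Katsura \cite{GK} used this sequence to compute heights of Calabi--Yau varieties.

We set $Q_n:=\Omega^1_X/B_n$. Both $B_n$ and $Q_n$ are sheaves of $k$-vector spaces, functorial in $X$. They become coherent after push-forward by the $n$-fold Frobenius, and so their Zariski and \'etale cohomologies agree.

Let $Z$ be a smooth projective connected curve, and let $C$ be the Cartier operator. Then $C^n$ induces a semilinear isomorphism $Q_{n,Z}\cong\Omega^1_Z$. Hence, the surjection $H^1(Z,\Omega^1_Z)\to H^1(Z,Q_n)$ is a map of one-dimensional spaces, and the trace descends to an isomorphism
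$$\int_Z:H^1(Z,Q_n)\to k .$$

\begin{Definition}
Let $X$ be smooth and projective, and let $\xi\in H^1(X,Q_n)$. For an integral curve $Z\subset X$ with normalization $\nu:\widetilde Z\to X$, we set $\langle\xi,Z\rangle:=\int_{\widetilde Z}\nu^*\xi$. We extend this additively to one-cycles.
\end{Definition}

\begin{Proposition}\label{prop:pairing}
This defines a pairing $H^1(X,Q_n)\times\CH_1(X)/p\to k$, which is $k$-linear in the first variable.
\end{Proposition}

\begin{proof}
On a smooth projective curve, every class lifts to $H^1(\Omega^1)$. Therefore, pull-back along a morphism of such curves multiplies the integral by the degree. It follows that $\langle\xi,\pi_*Z\rangle=\langle\pi^*\xi,Z\rangle$ for morphisms $\pi$ of smooth projective varieties.

By resolution of surfaces, it remains to prove $\langle\xi,\operatorname{div}g\rangle=0$ when $X$ is a surface and $\operatorname{div}g=\sum m_iD_i$ has simple normal crossing support. Let $\mathcal E:=\sum_i\Omega^2_X(D_i)$, a subsheaf of the sheaf of rational $2$-forms. The residue sequence
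$$0\to\Omega^2_X\to\mathcal E\to\bigoplus_i\Omega^1_{D_i}\to0$$
is compatible with Cartier operators. For a local function $a$ and $j<n$, the form
$$C^j(\dlog g\wedge a^{p^j-1}da)=\dlog g\wedge da$$
is exact. Thus, $\eta\mapsto C^n(\dlog g\wedge\eta)$ defines a map $Q_n\to\mathcal E$. Its residue along $D_i$ is $m_iC^n(\eta|_{D_i})$.

Consequently, the tuple $(m_iC^n(\xi|_{D_i}))_i$ lies in the kernel of
$$\bigoplus_iH^1(\Omega^1_{D_i})\to H^2(\Omega_X^2).$$
Up to sign, this map is the sum of the traces. Since the Cartier operator takes $p$-th roots of traces, we obtain $\sum m_i\langle\xi,D_i\rangle^{1/p^n}=0$. Raising to the $p^n$-th power gives the assertion.
\end{proof}

\subsection{Witt vector cohomology of threefolds}
Now, let $X$ be a smooth projective threefold. We set
$$K_n:=\ker\big(F:H^3(X,W_n\OO_X)\to H^3(X,W_n\OO_X)\big).$$
Composing two connecting homomorphisms gives a semilinear map
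$$\delta_n:H^1(X,Q_n)\to H^2(X,B_n)\to K_n .$$
The cokernel of the first arrow embeds into $H^2(X,\Omega^1_X)$, and the second arrow is onto by \eqref{eq:serre}. Hence,
\begin{equation}\label{eq:image}
\length(\operatorname{im}\delta_n)\geq\length K_n-h^2(\Omega^1_X).
\end{equation}

\begin{Lemma}\label{lem:unbounded}
If $H^3(X,W\OO_X)$ is not finitely generated over $W$, then the lengths of the $K_n$ are unbounded.
\end{Lemma}

\begin{proof}
The modules $H_n:=H^3(X,W_n\OO_X)$ have finite length. They form a surjective system with limit $H^3(X,W\OO_X)$. The cokernel of $F$ on $H_n$ has the same length as $K_n$, and the cokernel of $V$ is $H^3(X,\OO_X)$. From $p=FV$, we get
$$\length(H_n/pH_n)\leq\length K_n+h^3(\OO_X).$$
If this is bounded, then the system $H_n/pH_n$ is eventually constant. Lifts of a basis of its limit then generate every $H_n$, and so they generate $\varprojlim H_n$.
\end{proof}

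We will verify the hypothesis of this lemma by the following standard test.

\begin{Lemma}\label{lem:slopes}
Assume that $M:=H^3(X,W\OO_X)$ is finitely generated and that $V$ is injective on $M$. Then $h^3(\OO_X)=\sum(1-\lambda)$, where $\lambda$ runs with multiplicities through the slopes of $M\otimes\QQ$. These are the slopes less than $1$ of $H^3_{\rm cris}(X/W)$.
\end{Lemma}

\begin{proof}
On the torsion submodule of $M$, the operator $V$ is injective, hence bijective. As $M$ is $V$-adically separated, it is free. The length of $M/VM=H^3(X,\OO_X)$ is therefore the valuation of the determinant of $V=pF^{-1}$. The last assertion is \cite[II.3.5]{Il}.
\end{proof}

Finally, we need to pass from a threefold to its covers.

\begin{Lemma}\label{lem:cover}
Let $Y\dashrightarrow X$ be a dominant rational map of smooth projective threefolds, of degree prime to $p$. If $\CH^2(X)/p$ is infinite, then so is $\CH^2(Y)/p$.
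\end{Lemma}

\begin{proof}
Choose dense open subsets on which the map is a finite \'etale cover $Y'\to X'$. For a projective scheme $T$ of dimension at most $2$, the group $\CH_1(T)/p$ is finite. Indeed, it is generated by finitely many curves and by the groups $\Pic/p$ of resolutions of the two-dimensional components. By localization, $\CH_1(X')/p$ is infinite. It embeds into $\CH_1(Y')/p$, which is a quotient of $\CH_1(Y)/p$.
\end{proof}

\section{Pencils of ordinary surfaces}\label{sec:pencils}

Our aim in this section is to show that $\delta_n$ kills every class that is orthogonal to the vertical curves of a suitable fibration. We argue first over the ordinary locus, and then at the remaining fibers.

Let $f:X\to B$ be a surjective morphism from a smooth projective threefold to a smooth projective curve. If $\mathcal M:=R^2f_*\OO_X$ is invertible, then Frobenius induces a linear map $\mathcal M^{\otimes p}\to\mathcal M$. The corresponding section of $\mathcal M^{\otimes(1-p)}$ is the \emph{Hasse invariant}.

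\begin{Definition}\label{def:admissible}
We call $f$ \emph{admissible} if
\begin{enumerate}
\item its geometric generic fiber is an ordinary K3 surface (resp.\ an ordinary Abelian surface),
\item $\mathcal M$ is invertible, and all zeros of the Hasse invariant have order less than $p$, and
\item infinitely many smooth closed fibers have Picard rank $20$ (resp.\ $4$).
\end{enumerate}
\end{Definition}

For the rest of this section, $f$ is admissible.

\subsection{The ordinary fibers}
We choose a dense affine open subset $U\subset B$ over which $f$ is smooth with ordinary fibers. We may assume that the sheaves $R^if_*\OO_X$ and $R^if_*\Omega^1_{X/B}$ are locally free on $U$ and commute with base change there. We write $X_U:=f^{-1}(U)$.

\begin{Proposition}\label{prop:good}
Assume that $\xi\in H^1(X,Q_n)$ is orthogonal to all curves in the fibers over $U$. Then the image of $\xi$ in $H^2(X_U,B_n)$ is zero.
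\end{Proposition}

\begin{proof}
We restrict $f$ to $X_U$ and use the \'etale topology.
\medskip

{\sc Step 1}: Comparison with sheaves on the base.

Let $\Lambda^i:=R^if_*\FF_p$. Since the fibers are ordinary, the linearization of Frobenius on $R^if_*\OO$ is bijective. By the Artin--Schreier sequence and \cite[Proposition 4.1.1]{Ka2}, we have $\OO_U\otimes_{\FF_p}\Lambda^i\cong R^if_*\OO$.

On the other hand, proper base change gives $R^if_*f^{-1}\mathcal G=\mathcal G\otimes_{\FF_p}\Lambda^i$ for every sheaf $\mathcal G$ of $\FF_p$-vector spaces on $U$. Thus, $f^{-1}\OO_U\to\OO_{X_U}$ induces isomorphisms on all $R^if_*$. By induction on $n$, so does $f^{-1}W_n\OO_U\to W_n\OO_{X_U}$. By \eqref{eq:serre}, so does the inclusion
$$\mathcal B:=f^{-1}B_{n,U}\subset B_{n,X_U}.$$
It follows that $Q':=\Omega^1_{X_U}/\mathcal B\to Q_n$ is an isomorphism on cohomology. We let $\xi'\in H^1(X_U,Q')$ be the lift of $\xi|_{X_U}$.
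\medskip

{\sc Step 2}: The relative Hodge class of $\xi$ vanishes.

As $\mathcal B$ is contained in $f^*\Omega^1_U$, there is an exact sequence
\begin{equation}\label{eq:relative}
0\to f^*\Omega^1_U/\mathcal B\to Q'\to\Omega^1_{X_U/U}\to0 .
\end{equation}
Let $\gamma\in H^0(U,R^1f_*\Omega^1_{X_U/U})$ be the image of $\xi'$. For a closed point $b\in U$, the class $\gamma(b)\in H^1(X_b,\Omega^1)$ lifts $\xi|_{X_b}$. So, for every curve $Z\subset X_b$, we have
$$\gamma(b)\cdot c_1(Z)=\langle\xi,Z\rangle=0 .$$

The group $\Pic(X_b)/p$ embeds into $H^1(X_b,\Omega^1_{\log})$. Since $X_b$ is ordinary, we have $H^1(X_b,\Omega^1_{\log})\otimes k\cong H^1(X_b,\Omega^1)$ by \cite[Proposition 7.3]{BK}. For the fibers in Definition \ref{def:admissible}(3), the Picard rank equals $h^1(\Omega^1)$, and so classes of curves span $H^1(X_b,\Omega^1)$. By Serre duality, $\gamma(b)=0$ for infinitely many $b$. Hence, $\gamma=0$.
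\medskip

{\sc Step 3}: Conclusion.

By Step 2 and \eqref{eq:relative}, the class $\xi'$ comes, locally on $U$, from $R^1f_*(f^*\Omega^1_U/\mathcal B)$. The map $R^2f_*\mathcal B\to R^2f_*f^*\Omega^1_U$ is the inclusion
$$B_{n,U}\otimes_{\FF_p}\Lambda^2\subset\Omega^1_U\otimes_{\FF_p}\Lambda^2 .$$
Therefore, the connecting map $R^1f_*(f^*\Omega^1_U/\mathcal B)\to R^2f_*\mathcal B$ is zero. This shows that $\xi$ maps to zero in $H^0(U,R^2f_*B_n)$. The latter group equals $H^2(X_U,B_n)$, because $U$ is affine and $F^n_*B_n$ is coherent.
\end{proof}

\subsection{The remaining fibers}
The bound on the Hasse invariant enters through the next statement.

\begin{Proposition}\label{prop:bad}
For every closed point $b\in B$ and every $n$, the map $F$ is injective on $H^3_{X_b}(X,W_n\OO_X)$.
\end{Proposition}

\begin{proof}
Let $R:=\OO_{B,b}$, and let $K$ be its field of fractions. We write $P_n(R):=H^2(X_R,W_n\OO)$ and $P_n(K):=H^2(X_K,W_n\OO)$. The fibers have dimension $2$, and so $H^3(X_R,W_n\OO)=0$. Hence, the group in question is the cokernel of $P_n(R)\to P_n(K)$. For the same reason, the sequence
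$$P_{n-1}\xrightarrow{V}P_n\to P_1\to0$$
is exact over both $R$ and $K$.

Over $K$, the map $V$ is injective, because $H^1(X_K,W_n\OO)\to H^1(X_K,\OO)$ is onto. This is trivial in the K3 case. In the Abelian case, it can be checked after a finite separable extension of $K$. After a suitable such extension, $H^1(\OO)$ is spanned by classes coming from $H^1(\ZZ/p^n)$, and multiples of these classes lift by means of Teichm\"uller representatives.

Let $x\in P_n(K)$ be such that $Fx$ comes from $P_n(R)$. We show by induction on $n$ that $x$ comes from $P_n(R)$. Let $e$ generate $P_1(R)=\mathcal M_b$, and write $Fe=he$. Let $ce$, with $c\in K$, be the image of $x$ in $P_1(K)$. Then $c^ph\in R$. Since $h$ has order less than $p$, we get $c\in R$. This settles $n=1$.

For $n>1$, we may subtract an element of $P_n(R)$ and assume that $x=Vy$. Let $z\in P_n(R)$ map to $Fx=VFy$. As $P_1(R)\to P_1(K)$ is injective, we have $z=Vz'$ for some $z'\in P_{n-1}(R)$. As $V$ is injective over $K$, the element $z'$ maps to $Fy$. By induction, $y$ comes from $P_{n-1}(R)$.
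\end{proof}

\subsection{Vertical curves}
The two propositions combine to give our criterion.

\begin{Theorem}\label{thm:criterion}
Let $f:X\to B$ be admissible, and let $\Gamma\subset\CH^2(X)/p$ be the span of the curves contained in fibers. Then
$$\dim_{\FF_p}\Gamma\geq\length K_n-h^2(\Omega^1_X)\qquad\text{for all }n.$$
In particular, $\Gamma$ is infinite if $H^3(X,W\OO_X)$ is not finitely generated.
\end{Theorem}

\begin{proof}
Let $\xi\in H^1(X,Q_n)$ be orthogonal to $\Gamma$, and set $D:=X\setminus X_U$. By Proposition \ref{prop:good}, the image of $\xi$ in $H^2(X,B_n)$ lifts to $H^2_D(X,B_n)$. By \eqref{eq:serre} and Proposition \ref{prop:bad}, the connecting map
$$H^2_D(X,B_n)\to H^3_D(X,W_n\OO_X)$$
is zero. Thus, $\delta_n(\xi)=0$.

By Proposition \ref{prop:pairing}, the classes orthogonal to $\Gamma$ form a $k$-subspace of codimension at most $\dim_{\FF_p}\Gamma$. So this number bounds the length of the image of $\delta_n$. Now apply \eqref{eq:image} and Lemma \ref{lem:unbounded}.
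\end{proof}

\section{Fermat threefolds}\label{sec:fermat}

We now construct an admissible fibration on a quotient of the Fermat threefold, and we compute its slopes. From here on, $k=\Fbar$. Let $m\geq5$ and $p\nmid2m$, and let $Y\subset\PP^4$ be the closure of
$$x_1^m+x_2^m+x_3^m+x_4^m+1=0 .$$
We set $s:=\lfloor(m-1)/4\rfloor\geq1$.

\subsection{A pencil of K3 surfaces}
The group $G:=\{\zeta\in\mu_m^4:\zeta_1\zeta_2\zeta_3\zeta_4=1\}$ has order $m^3$ and acts on $Y$. The field $k(Y)^G$ is generated by $y_i:=x_i^m$ and $t:=x_1x_2x_3x_4$, with the relations $\sum y_i=-1$ and $\prod y_i=t^m$. Hence, $Y/G$ is birational to the total space of the pencil of quartics
\begin{equation}\label{eq:quartic}
\Phi_t:=y_1y_2y_3y_4-t^m(y_1+y_2+y_3+y_4)^4=0
\end{equation}
in $\PP^3$. For $m=5$, this is the known fibration of a mirror quintic by mirror quartics, see \cite{DHNT}.

Suppose that $t\neq0$ and $256t^m\neq1$. Then the singularities of \eqref{eq:quartic} are the six points $y_i=y_j=\sum y_l=0$, and they are of type $A_3$. Resolving them simultaneously, we obtain a smooth projective family of K3 surfaces of Picard rank at least $19$. By \cite{CP}, it extends to a morphism
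$$f:X\to\PP^1$$
from a smooth projective threefold.

\begin{Lemma}\label{lem:quotient}
The threefold $X$ has the following properties.
\begin{enumerate}
\item The forms $\Omega_a:=t^{a-m}\,dy_1\wedge dy_2\wedge dy_3$ with $1\leq a\leq s$ are a basis of $H^0(X,\omega_X)$.
\item $H^2(X,\OO_X)=0$, and $H^3(X,W\OO_X)\cong H^3(Y,W\OO_Y)^G$.
\end{enumerate}
\end{Lemma}

\begin{proof}
A basis of $H^0(Y,\omega_Y)$ is given by the forms
$$x_1^{a_1}x_2^{a_2}x_3^{a_3}x_4^{a_4-m}\,\dlog x_1\wedge\dlog x_2\wedge\dlog x_3,\qquad a_i\geq1,\quad\textstyle\sum a_i<m .$$
The $G$-invariant ones are those with all $a_i$ equal, and they are non-zero multiples of the $\Omega_a$.

Regular forms on $X$ pull back to regular invariant forms on $Y$. Conversely, suppose that $\Omega_a$ has order $r$ along a prime divisor of $X$. Extend this valuation to $k(Y)$, with ramification index $e$. The extension is tame, and so $\Omega_a$ acquires order $e(r+1)-1$. This number is non-negative, whence $r\geq0$. This proves (1).

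By \cite{CR}, birational morphisms of smooth projective varieties induce isomorphisms on $H^i(\OO)$, and hence on $H^i(W_n\OO)$. Resolving graphs by \cite{CP}, we obtain functorial pull-backs along dominant rational maps of threefolds. In particular, there are maps
$$H^i(X,W_n\OO_X)\to H^i(Y,W_n\OO_Y)^G .$$
For $n=1$, they are injective, since the degree $m^3$ is prime to $p$. Thus, $H^2(X,\OO_X)=0$. For $n=1$ and $i=3$, the map is bijective by (1). The exact sequences $0\to H^3(W_{n-1}\OO)\to H^3(W_n\OO)\to H^3(\OO)\to0$ now give (2) by induction.
\end{proof}

\begin{Proposition}\label{prop:fermat admissible}
If $p\equiv1\bmod4$ or $p>2m$, then $f$ is admissible.
\end{Proposition}

\begin{proof}
Since $H^2(X,\OO_X)=0$, the sheaf $\mathcal M=R^2f_*\OO_X$ has no global sections. So it is torsion-free, and hence invertible. By relative duality, $\mathcal M^{-1}=f_*\omega_{X/\PP^1}$.

The invertible sheaf $f_*\omega_X$ has the basis of global sections $\Omega_a=t^{a-1}\Omega_1$, $1\leq a\leq s$. Therefore, it has degree $s-1$, and $\Omega_1$ generates it over $\mathbb A^1$. Let $\omega_t$ be the standard residue form of the quartic $\Phi_t$. In the chart $\sum y_i=-1$, we have
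$$dy_1\wedge dy_2\wedge dy_3=\pm\, d(t^m)\wedge\omega_t,$$
that is, $\Omega_1=\pm m\,dt\wedge\omega_t$. Hence, $\mathcal M^{-1}$ has degree $s+1$, and $\omega_t$ generates it over $\mathbb A^1$.

With respect to $\omega_t$, the Hasse invariant is the coefficient of $(y_1y_2y_3y_4)^{p-1}$ in $\Phi_t^{p-1}$, see \cite[2.3.7]{Ka1}. This coefficient is
$$A(t)=\sum_{j=0}^{\lfloor(p-1)/4\rfloor}\frac{(4j)!}{(j!)^4}\,t^{mj},$$
and none of the displayed coefficients vanishes modulo $p$. In particular, the generic fiber is ordinary.

The roots of $A$ are non-zero. As $p\nmid m$, their multiplicities are at most $(p-1)/4$. At infinity, the Hasse invariant has order
$$(s+1)(p-1)-m\lfloor(p-1)/4\rfloor .$$
This is less than $p$ if and only if
\begin{equation}\label{eq:infinity}
m\lfloor(p-1)/4\rfloor\geq s(p-1).
\end{equation}
We have $4s\leq m-1$. So \eqref{eq:infinity} holds if $p\equiv1\bmod4$. If $p\equiv3\bmod4$, then it follows from $m(p-3)\geq(m-1)(p-1)$, which is equivalent to $p>2m$.

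Finally, almost all closed fibers are ordinary K3 surfaces over $\Fbar$. They satisfy the Tate conjecture by \cite{Ny}. Thus, their Picard ranks are even and at most $20$, see \cite{Ar}. Being at least $19$, they equal $20$.
\end{proof}

\subsection{Slopes}
We start with an elementary observation.

\begin{Lemma}\label{lem:orbit}
Let $m\geq5$, $m\neq8$, and let $u\not\equiv1$ be a unit modulo $m$. Then there are integers $0<a<m/4$ and $i\geq1$ such that the residue of $u^ia$ modulo $m$ lies in $(m/2,m)$.
\end{Lemma}

\begin{proof}
We may assume that $1<u<m$. If $u>m/2$, take $a=i=1$. If $u=2$, then $m$ is odd, and we take $a=1$ and the largest power of $2$ below $m$.

Otherwise, $3\leq u<m/2$, and so $m\geq7$. If $m=7$, then $u=3$ and $u^3\equiv6$. If $m\geq9$, set $a:=\lfloor m/(2u)\rfloor+1$, so that $m/2<ua<m$. For $m>12$, we have $a\leq m/6+1<m/4$. For $9\leq m\leq12$, we have $a=2<m/4$, because $u$ is a unit.
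\end{proof}

\begin{Proposition}\label{prop:fermat witt}
If $m\neq8$ and $p\not\equiv1\bmod m$, then $H^3(X,W\OO_X)$ is not finitely generated.
\end{Proposition}

\begin{proof}
The $G$-invariant part of the third cohomology of $Y$ is a sum of lines, one for each character $(a,a,a,a,-4a)$ with $0<a<m$ and $m\nmid4a$. Denoting fractional parts by braces, we set
$$q(a):=4\{a/m\}+\{-4a/m\}-1=\lfloor4a/m\rfloor .$$
The eigenvalues of Frobenius on these lines are Jacobi sums, and their valuations are given by Stickelberger's theorem, see \cite{SK}. Namely, an orbit $O$ of multiplication by $p$ contributes $|O|$ slopes, each equal to the average of $q$ over $O$.

By Lemma \ref{lem:quotient}, the operator $V$ is injective on $H^3(X,W\OO_X)$. If this module were finitely generated, then Lemma \ref{lem:slopes} would give
$$s=\sum_O\max\Big(0,\ \sum_{a\in O}\big(1-q(a)\big)\Big).$$
Now, $s$ is the number of $a$ with $q(a)=0$. The term belonging to $O$ is at most the number of such $a$ in $O$. It is strictly smaller if $O$ contains both an element with $q=0$ and an element with $q\geq2$. By Lemma \ref{lem:orbit}, there is such an orbit, a contradiction.
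\end{proof}

\subsection{The dichotomy}
We can now prove the main result.

\begin{Theorem}\label{thm:fermat}
Let $m\geq5$, $m\neq8$, and $p\nmid m$. Assume that $p>2m$ or $p\equiv1\bmod4$. Then the following are equivalent:
\begin{enumerate}
\item $p\not\equiv1\bmod m$.
\item $\CH^2(Y)/p$ is infinite.
\item $\Griff^2(Y)[p]$ is infinite.
\item $\CH^2(Y)[p]$ is infinite.
\end{enumerate}
\end{Theorem}

\begin{proof}
Assume (1). By Propositions \ref{prop:fermat admissible} and \ref{prop:fermat witt} and Theorem \ref{thm:criterion}, the group $\CH^2(X)/p$ is infinite. Lemma \ref{lem:cover} gives (2).

Let $T\subset\CH^2(Y)$ be the subgroup of homologically trivial classes, that is, of classes of degree zero. It is a torsion group by \cite[Th\'eor\`eme 3]{So}, and $\CH^2(Y)\cong\ZZ\oplus T$. Algebraically trivial classes form a divisible group, and so $\Griff^2(Y)/p=T/p$.

If a torsion group has finite $p$-torsion, then its $p$-primary part is the sum of a finite group and finitely many copies of $\QQ_p/\ZZ_p$. Such a group is finite modulo $p$, and all its quotients have finite $p$-torsion. Applied to $\Griff^2(Y)$, this shows (2)$\Rightarrow$(3). Applied to $T$, it shows (3)$\Rightarrow$(4).

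The implication (4)$\Rightarrow$(1) is known, and we recall the argument. If $p\equiv1\bmod m$, then the Newton and Hodge polygons of $Y$ agree, again by Stickelberger's theorem. The crystalline cohomology of $Y$ is torsion-free. Hence, $Y$ is ordinary, and $H^1_{\text{\'et}}(Y,\Omega^2_{\log})$ is finite by \cite[Proposition 7.3]{BK}. By theorems of Suslin and of Bloch--Gabber--Kato, see \cite{GL}, the sequence of Zariski sheaves
$$0\to\mathcal K_2\xrightarrow{p}\mathcal K_2\to\Omega^2_{\log}\to0$$
is exact. Since $\CH^2(Y)=H^2(Y,\mathcal K_2)$, the group $\CH^2(Y)[p]$ is a quotient of $H^1_{\rm Zar}(Y,\Omega^2_{\log})$. The latter embeds into the finite \'etale group.
\end{proof}

\begin{Remark}
Suppose that the conditions of the theorem hold. Let $Z$ be the Fermat curve of degree $m$, and let $J$ be its Jacobian. By \cite{SK}, the threefold $Z^3$ dominates $Y$ with degree prime to $p$, and so $\CH^2(Z^3)/p$ is infinite. The Poincar\'e divisor on $J\times Z$ restricts to the diagonal of $Z\times Z$ up to fibers. Hence, the restriction $\CH^2(J^3)/p\to\CH^2(Z^3)/p$ has finite cokernel, and $\CH^2(J^3)/p$ is infinite, too.

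When $J$ is supersingular, this conflicts with the vanishing of $\Griff^2$ for supersingular Abelian varieties asserted in \cite{Gr}. We have not re-examined the argument of that article, and we use nothing from it.
\end{Remark}

\subsection{Small characteristics and other open cases}\label{subsec:small}
For odd $p$, the assumption on the characteristic is used only through \eqref{eq:infinity}. We do not treat $p=2$, nor the primes $p\equiv3\bmod4$ below $2m$ for which \eqref{eq:infinity} fails. For $m=8$, Lemma \ref{lem:orbit} fails only for $u=3$. Thus, Theorem \ref{thm:fermat} also holds for octics unless $p\equiv3\bmod8$.

We do not know whether $\CH^2(X)/p$ is infinite for every smooth projective threefold over $\Fbar$ such that $H^3(X,W\OO_X)$ is not finitely generated.

\section{Fiber products of elliptic surfaces}\label{sec:products}

We end with the threefolds on which complex multiplication cycles were first studied \cite{Sch1}.

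\subsection{General fiber products}
Let $E_1,E_2\to B$ be relatively minimal, semistable, and non-isotrivial elliptic surfaces with sections over $\Fbar$. Let $h_1,h_2$ be their Hasse invariants. The singularities of $E_1\times_BE_2$ are ordinary double points, and we let $f:X\to B$ be the result of blowing them up.

\begin{Proposition}\label{prop:products}
If all zeros of $h_1h_2$ have order less than $p$, then $f$ is admissible.
\end{Proposition}

\begin{proof}
The generic fibers are ordinary, because their $j$-invariants $j_1,j_2$ are not constant. Ordinary double points are rational singularities. By the K\"unneth formula, $R^2f_*\OO_X$ is therefore invertible, with Hasse invariant $h_1h_2$.

A product of two isogenous ordinary elliptic curves over $\Fbar$ has Picard rank $4$. So it remains to find infinitely many pairs of isogenous fibers, for which we follow Chai and Oort \cite{CO}. Write $j_2=u^{p^a}$ with $du\neq0$, and consider $g_n:=u-j_1^{p^n}$ for $n\geq1$. The degree of $g_n$ tends to infinity, whereas $dg_n=du$ does not depend on $n$. A zero of $g_n$ of order $e$ is a zero of $du$ of order at least $e-1$. Hence, the number of distinct zeros of $g_n$ tends to infinity. Smooth fibers over such a zero are related by a power of Frobenius.
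\end{proof}

\subsection{Kuga--Sato threefolds}
Now, let $B=X_1(N)$ with $N\geq5$, and let $E_1=E_2$ be the universal elliptic surface.

\begin{Theorem}
Assume that $p\nmid2N$, and that some eigenvalue of $T_p$ on $S_4(\Gamma_1(N))$ is not a $p$-adic unit. Then the curves in the fibers of $f$ span an infinite subgroup of $\CH^2(X)/p$.
\end{Theorem}

\begin{proof}
By Igusa's theorem \cite[12.4.3]{KM}, the zeros of $h_1=h_2$ are simple. So $f$ is admissible by Proposition \ref{prop:products}. In view of Theorem \ref{thm:criterion}, we have to show that $M:=H^3(X,W\OO_X)$ is not finitely generated.

Let $\omega$ be the Hodge bundle on $B$. The inversions of the two factors act on $X$. The summand of $H^i(X,\OO_X)$ on which both act by $-1$ is $H^{i-2}(B,\omega^{-2})$. For $i=2$, it is zero. For $i=3$, it is all of $H^3(X,\OO_X)$, and has dimension $r:=\dim S_4(\Gamma_1(N))$. As $p$ is odd, both inversions act by $-1$ on $M$. Thus, the connecting map $H^2(X,\OO_X)\to M$ vanishes, and $V$ is injective on $M$.

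By \cite{De} and \cite{Sc}, the eigenvalues of Frobenius on the third cohomology of $X$ are the roots of $r$ polynomials
$$x^2-a_px+\chi(p)p^3,$$
together with eigenvalues divisible by $p$. Here, $a_p$ runs through the eigenvalues of $T_p$, and $\chi(p)$ is a root of unity. Each polynomial contributes at most one slope less than $1$, and this slope is zero only if $a_p$ is a unit. Hence, $\sum_{\lambda<1}(1-\lambda)<r$. By Lemma \ref{lem:slopes}, $M$ is not finitely generated.
\end{proof}

\begin{Remark}
For every odd $p$, the hypothesis holds for some $N$. Indeed, a form of weight $4$ and level prime to $p$ has $a_p=0$ if it has complex multiplication by a field in which $p$ is inert.
\end{Remark}

\begin{thebibliography}{DHNT}
\bibitem[Ar]{Ar} M.~Artin, \emph{Supersingular K3 surfaces}, Ann. Sci. \'Ec. Norm. Sup\'er. 7 (1974).
\bibitem[BK]{BK} S.~Bloch, K.~Kato, \emph{$p$-adic \'etale cohomology}, Publ. Math. IH\'ES 63 (1986).
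\bibitem[CO]{CO} C.-L.~Chai, F.~Oort, \emph{Hypersymmetric abelian varieties}, Pure Appl. Math. Q. 2 (2006).
\bibitem[CR]{CR} A.~Chatzistamatiou, K.~R\"ulling, \emph{Higher direct images of the structure sheaf in positive characteristic}, Algebra Number Theory 5 (2011).
\bibitem[Cl]{Cl} H.~Clemens, \emph{Homological equivalence, modulo algebraic equivalence, is not finitely generated}, Publ. Math. IH\'ES 58 (1983).
\bibitem[CP]{CP} V.~Cossart, O.~Piltant, \emph{Resolution of singularities of threefolds in positive characteristic I, II}, J. Algebra 320 (2008) and 321 (2009).
\bibitem[De]{De} P.~Deligne, \emph{Formes modulaires et repr\'esentations $\ell$-adiques}, S\'eminaire Bourbaki, exp.~355 (1969).
\bibitem[DHNT]{DHNT} C.~Doran, A.~Harder, A.~Novoseltsev, A.~Thompson, \emph{Calabi--Yau threefolds fibred by mirror quartic K3 surfaces}, Adv. Math. 298 (2016).
\bibitem[GK]{GK} G.~van der Geer, T.~Katsura, \emph{On the height of Calabi--Yau varieties in positive characteristic}, Doc. Math. 8 (2003).
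\bibitem[GL]{GL} T.~Geisser, M.~Levine, \emph{The $K$-theory of fields in characteristic $p$}, Invent. Math. 139 (2000).
\bibitem[GJ]{GJ} B.~B.~Gordon, K.~Joshi, \emph{Griffiths groups of supersingular abelian varieties}, Canad. Math. Bull. 45 (2002).
\bibitem[Gr]{Gr} O.~Gregory, \emph{Torsion codimension $2$ cycles on supersingular abelian varieties}, Canad. Math. Bull. 66 (2023).
\bibitem[Il]{Il} L.~Illusie, \emph{Complexe de de Rham--Witt et cohomologie cristalline}, Ann. Sci. \'Ec. Norm. Sup\'er. 12 (1979).
\bibitem[IR]{IR} L.~Illusie, M.~Raynaud, \emph{Les suites spectrales associ\'ees au complexe de de Rham--Witt}, Publ. Math. IH\'ES 57 (1983).
\bibitem[Ka1]{Ka1} N.~Katz, \emph{Algebraic solutions of differential equations}, Invent. Math. 18 (1972).
\bibitem[Ka2]{Ka2} N.~Katz, \emph{$p$-adic properties of modular schemes and modular forms}, Lecture Notes in Math. 350 (1973).
\bibitem[KM]{KM} N.~Katz, B.~Mazur, \emph{Arithmetic moduli of elliptic curves}, Ann. of Math. Stud. 108 (1985).
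\bibitem[MS]{MS} A.~Merkurjev, A.~Suslin, \emph{$K$-cohomology of Severi--Brauer varieties and the norm residue homomorphism}, Izv. Akad. Nauk SSSR 46 (1982).
\bibitem[Ny]{Ny} N.~Nygaard, \emph{The Tate conjecture for ordinary K3 surfaces over finite fields}, Invent. Math. 74 (1983).
\bibitem[SS]{SS} F.~Scavia, F.~Suzuki, \emph{Vanishing of degree $3$ unramified cohomology over finite fields}, arXiv:2609.36188.
\bibitem[Sch1]{Sch1} C.~Schoen, \emph{Complex multiplication cycles on elliptic modular threefolds}, Duke Math. J. 53 (1986).
\bibitem[Sch2]{Sch2} C.~Schoen, \emph{On the image of the $\ell$-adic Abel--Jacobi map for a variety over the algebraic closure of a finite field}, J. Amer. Math. Soc. 12 (1999).
\bibitem[Sch3]{Sch3} C.~Schoen, \emph{Complex varieties for which the Chow group mod $n$ is not finite}, J. Algebraic Geom. 11 (2002).
\bibitem[Sc]{Sc} A.~Scholl, \emph{Motives for modular forms}, Invent. Math. 100 (1990).
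\bibitem[Schr]{Schr} S.~Schreieder, \emph{Infinite torsion in Griffiths groups}, J. Eur. Math. Soc. 27 (2025).
\bibitem[Se]{Se} J.-P.~Serre, \emph{Sur la topologie des vari\'et\'es alg\'ebriques en caract\'eristique $p$}, Symposium internacional de topolog\'ia algebraica, Mexico City (1958).
\bibitem[SK]{SK} T.~Shioda, T.~Katsura, \emph{On Fermat varieties}, T\^ohoku Math. J. 31 (1979).
\bibitem[So]{So} C.~Soul\'e, \emph{Groupes de Chow et $K$-th\'eorie de vari\'et\'es sur un corps fini}, Math. Ann. 268 (1984).
\bibitem[To]{To} B.~Totaro, \emph{Complex varieties with infinite Chow groups modulo $2$}, Ann. of Math. 183 (2016).
\end{thebibliography}

\end{document}
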